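\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\roll}{\mathrm{roll}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{definition}{Definition}[section]

\title[Irreducible 4-manifolds with negative $c_1^2$]
{Irreducible 4-manifolds with order two fundamental group and negative $c_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

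\begin{abstract}
Let $R$ be a closed, oriented, smoothable $4$--manifold with order two $\pi_1$, odd intersection form, $b_2^+=m$ and $b_2^-=n$. Irreducible smooth structures on $R$ have so far been found only when $c_1^2=2e+3\sigma=4+5m-n$ is non-negative. We show that $R$ admits infinitely many irreducible smooth structures whenever $m$ is odd and $5m+4<n\leq 6m+3$. In particular, $c_1^2$ takes every negative integer value on irreducible $4$--manifolds with order two fundamental group. The examples are built from free quotients of a K3 surface by blow-ups, circle sums and knot surgeries. Their irreducibility is detected by the real Seiberg--Witten degree.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the geography of irreducible $4$--manifolds. A closed smooth $4$--manifold is \emph{irreducible} if each of its connected sum decompositions has a homotopy $4$--sphere as a summand. We work with the homeomorphism types
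\[
R_{m,n}=L_2\,\#\, m\CP\,\#\, n\CPb ,
\]
where $L_2$ is the spun of $\mathbb{RP}^3$, a rational homology $4$--sphere with $\pi_1\cong\Z_2$. We ask which of them carry an irreducible smooth structure. Blowing up raises $n$ but destroys irreducibility, so the hard cases are those where $n$ is large compared to $m$. This is measured by $c_1^2=2e+3\sigma=4+5m-n$.

Most known irreducible manifolds are derived from minimal symplectic ones, which are irreducible when $\pi_1$ is finite \cite{HaK}. This approach fills a large part of the simply--connected geography plane \cite{ABBKP}, but by work of Taubes \cite{Tau} it is confined to $c_1^2\geq 0$. The $3/2$--conjecture predicts that the same inequality holds for all irreducible simply--connected $4$--manifolds.

For order two fundamental group, Arabadji and Morgan \cite[Theorem 1]{AM}, building on \cite{Tor,BSS1}, showed that $R_{m,n}$ has an irreducible smooth structure whenever $0<m\leq n\leq 5m+4$, unless $m=n\leq 7$. Baykur \cite{Bay} has since produced signature zero examples as small as $b_2^+=b_2^-=1$. Definite examples with $b_2\leq 4$ are given in \cite{SS,BSS2}, following the exotic definite manifolds of \cite{LLP}. All of these have $c_1^2\geq 0$. The existence of an irreducible $R_{m,n}$ with $c_1^2<0$ is left open in \cite{AM}, where it is noted that no irreducible $4$--manifold with $b_1=0$ and $c_1^2<0$ was known; see also the introduction of \cite{BSS2}. We show that such manifolds exist.

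\begin{theorem}\label{thm:main}
Let $m$ be odd and let $5m+4<n\leq 6m+3$. Then $R_{m,n}$ admits infinitely many pairwise non-diffeomorphic irreducible smooth structures.
\end{theorem}

Together with \cite[Theorem 1]{AM}, this raises the slope of the known region from $5$ to $6$ when $m$ is odd.

\begin{corollary}\label{cor:region}
If $m$ is odd and $m<n\leq 6m+3$, then $R_{m,n}$ and $R_{n,m}$ admit irreducible smooth structures.
\end{corollary}

The smallest new cases are $R_{3,20}$ and $R_{3,21}$. Along the line $n=6m+3$ we have $c_1^2=1-m$, and $e/|\sigma|$ tends to $7/5$. So the inequality $2e\geq 3|\sigma|$ fails for irreducible manifolds with $\pi_1\cong\Z_2$, even asymptotically. We do not decide whether every $R_{m,n}$ has an irreducible smooth structure, and we do not claim that the universal covers of our examples are irreducible. Section \ref{sec:summary} describes what remains.

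\subsubsection*{Summary of techniques}
Irreducibility of a manifold with order two $\pi_1$ is usually deduced from irreducibility of its universal cover. We use instead an invariant of the covering involution: the degree of the real Seiberg--Witten map, defined by Miyazawa \cite{Miy} and studied further by Baraglia \cite{Bar}. It comes from the real theory of Tian--Wang \cite{TW} and, for free involutions, from Nakamura's $\mathrm{Pin}^-(2)$--monopoles \cite{Nak}. The degree obeys a blow-up formula. Our aim is to start with a blown-up manifold and spoil the symmetry which that formula imposes.

The construction rests on two observations. First, a circle sum (in the sense of \cite{BSS1}) of two free quotients of a K3 surface has nonzero degree, and yet it contains a torus of \emph{positive} square which carries $\pi_1$. After blowing up, we get a square zero torus that meets each exceptional sphere once. Second, Fintushel--Stern knot surgery \cite{FS98} on such a torus, using the pretzel knot $P(-2,3,7)$, multiplies the degree by $3$ for half of the real spin$^c$ structures and by $1$ for the other half. We extract this from Miyazawa's computation for roll-spun knots. Changing the sign of one exceptional class exchanges the two halves, so after the surgery no blow-up can be split off.

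\subsubsection*{Outline of paper}
Section \ref{sec:background} reviews the topological classification, the degree, and the surgeries we use. In Section \ref{sec:prelim} we compute the effect of these surgeries on the degree and construct the tori. Section \ref{sec:blocks} produces building blocks from a real quartic surface. We prove Theorem \ref{thm:main} in Section \ref{sec:proof}, and take stock of the geography in Section \ref{sec:summary}.

\section{Background}\label{sec:background}

\subsection{Topological classification}
We need the following consequence of \cite[Theorem C]{HK}; see \cite[Section 2.1]{AM}.

\begin{proposition}\label{prop:top}
A closed, smooth, oriented $4$--manifold with $\pi_1\cong\Z_2$, odd intersection form, $b_2^+=m$ and $b_2^-=n$ is homeomorphic to $R_{m,n}$.
\end{proposition}

\subsection{Real spin$^c$ structures and their degrees}
References for this subsection are \cite{Nak,Li,Miy,Bar}. Let $M$ be a compact oriented manifold of dimension $3$ or $4$ with an orientation--preserving involution $\tau$. Write $H^i_-(M)$ for the $(-1)$--eigenspace of $\tau^*$ on $H^i(M;\R)$, and set $\beta^1(M)=\dim H^1_-(M)$. In dimension four, let $\beta^+(M)$ be the dimension of a maximal positive definite subspace of $H^2_-(M)$.

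A \emph{real structure} $\s$ on $M$ is a spin$^c$ structure together with an antilinear isometric involution $\iota$ of the spinor bundle which covers $\tau$ and commutes with Clifford multiplication $\rho$. Let $\cS(M)$ be the set of isomorphism classes. If it is nonempty, it is a torsor over the group of line bundles with an antilinear involution covering $\tau$. A homotopy $4$--sphere has at most one real structure.

Suppose $M=W_1\cup_Y W_2$ is an invariant decomposition, with $Y/\tau$ connected and $\beta^1(Y)=0$. An automorphism of a real structure on $Y$ is a map $g\colon Y\to U(1)$ with $g\circ\tau=\bar g$. It is homotopic through such maps to $\pm1$, so it extends over $W_1$. Hence
\begin{equation}\label{eq:fiberproduct}
\cS(M)=\cS(W_1)\times_{\cS(Y)}\cS(W_2).
\end{equation}

Now let $M$ be a closed connected $4$--manifold with $\beta^1(M)=0$, and let $\s\in\cS(M)$. Fix an invariant metric and an invariant spin$^c$ connection $A_0$. Let $\iota$ act on imaginary forms by $-\tau^*$. From now on all forms and spinors are taken to be $\iota$--invariant. With the conventions of \cite{KM}, the real Seiberg--Witten map is
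\begin{equation}\label{eq:SW}
F(a,\phi)=\big(d^*a,\ \ d^+a+\tfrac12F^+_{A_0^t}-q(\phi),\ \ D_{A_0}\phi+\rho(a)\phi\big),
\qquad \rho(q(\phi))=(\phi\phi^*)_0 .
\end{equation}
It is a proper Fredholm map of index $(c_1(\s)^2-\sigma(M))/8-\beta^+(M)$. We regard it as a map from $L^2_1$ to $L^2$; by elliptic regularity the choice of completion does not matter.

A smooth proper Fredholm map of index zero between Hilbert spaces has a degree, which is the signed count of a regular fiber and is well defined up to sign. It has the usual homotopy invariance and the usual local version on open sets \cite{ET}.

\begin{definition}
If $F$ has index zero, let $\deg(M,\s)\in\Z_{\geq0}$ be the absolute value of its degree. Otherwise set $\deg(M,\s)=0$. We call $\s$ \emph{basic} if $\deg(M,\s)\neq0$.
\end{definition}

The degree is invariant under equivariant orientation--preserving diffeomorphisms. Suppose $M$ is $S^4$ or $S^1\times S^3$, the involution $\tau$ is an isometry of the standard metric, and $\beta^1(M)=0$. By positive scalar curvature, $F$ has a single zero and it is nondegenerate. So every real structure on $M$ has degree one.

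Most of our involutions are deck transformations of the double cover $\widetilde X\to X$ given by a class $\ell\in H^1(X;\Z_2)$. When $\pi_1(X)\cong\Z_2$, $\ell$ always denotes the nonzero class. We write $\cS(X)$ and $\deg(X,\s)$ for the corresponding objects on $\widetilde X$. Then $\cS(X)$ is a torsor over $H^2(X;\Z_\ell)$, where $\Z_\ell$ is the local system defined by $\ell$. We regard $c(\s):=c_1(\s)$ as an element of $H^2(X;\R_\ell)=H^2_-(\widetilde X)$, so that $c(\s+u)=c(\s)+2u$. The intersection form on this space is one half of the form on $\widetilde X$.

Our one nontrivial gauge--theoretic input is the following.

\begin{theorem}[Miyazawa {\cite[Section 4]{Miy}}]\label{thm:miy}
Let $K$ be the pretzel knot $P(-2,3,7)$, and let $K^{\roll}\subset S^4$ be its $1$--roll spun $2$--knot. The double cover of $S^4$ branched along $K^{\roll}$ is a homotopy $4$--sphere, and its real structure has degree $3$.
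\end{theorem}

The letter $K$ denotes this knot throughout. It has determinant one, and $18$--surgery on it is a lens space \cite{FS80}.

\subsection{Circle sums and knot surgery}\label{sec:ops}
Let $X_1$ and $X_2$ be closed oriented $4$--manifolds with $\pi_1\cong\Z_2$, and let $\gamma_i\subset X_i$ be a circle with $\ell(\gamma_i)=1$. A \emph{circle sum} of $X_1$ and $X_2$ is obtained by removing framed neighborhoods $\nu\gamma_i\cong S^1\times D^3$ and gluing the boundaries by the product of the identity of $S^1$ and a reflection of $S^2$. It again has $\pi_1\cong\Z_2$, and both $e$ and $\sigma$ are additive.

For a knot $J\subset S^3$, let $Z_J=S^1\times(S^3\setminus\nu J)$, and let $\ell$ be the mod $2$ linking number with $J$. We identify $\partial Z_J$ with $T^3$ using the circle factor $\zeta$, the meridian $\mu$ and the longitude $\lambda$. Thus $\ell(\mu)=1$ and $\ell(\zeta)=\ell(\lambda)=0$. For the unknot $O$ we have $Z_O=T^2\times D^2$, with $\lambda=\partial D^2$.

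Let $\pi_1(X)\cong\Z_2$, and let $T\subset X$ be a square zero torus with $\ell|_T\neq0$. Identify $\nu T$ with $Z_O$ preserving both the orientation and $\ell$. We call
\[
X_K=(X\setminus\nu T)\cup Z_K
\]
the result of \emph{knot surgery} on $T$.

\begin{lemma}\label{lem:knottop}
If an embedded sphere meets $T$ transversely in one point, then $\pi_1(X_K)\cong\Z_2$, and $X_K$ has the same intersection form as $X$.
\end{lemma}

\begin{proof}
The sphere shows that $\pi_1(X\setminus\nu T)\cong\Z_2$. By Seifert--Van Kampen, $\pi_1(X_K)$ is the quotient of $\pi_1(S^3\setminus K)$ by the relations $\mu^2=\lambda=1$. These imply the relation for $18$--surgery, so the group is cyclic, and therefore it is $\Z_2$. The standard map $Z_K\to Z_O$ is the identity on the boundary and a homology equivalence. It extends to a degree one homology equivalence $X_K\to X$.
\end{proof}

\section{Preliminary constructions and computations}\label{sec:prelim}

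\subsection{A product formula}\label{sec:product}
Let $(M,\tau)$ be closed and connected with $\beta^1(M)=0$. We consider invariant decompositions $M=W_1\cup_YW_2$, with $\tau$ free on $Y$, of two types:
\begin{enumerate}[(A)]
\item $Y$ is connected, and $Y/\tau$ is $S^1\times S^2$ or $T^3$.
\item $W_2=V\sqcup\tau V$, where $V$ is connected and $\partial V$ is $S^3$ or a lens space.
\end{enumerate}
In both cases $\beta^1(Y)=0$, and so $\beta^1(W_i)=0$ by Mayer--Vietoris. We will show that the degree is multiplicative under these decompositions. Gluing results of this kind are proved in \cite[Section 2]{Miy}, \cite{MPT} and \cite{Bar}. We give a direct proof of the version we need, using Bauer's idea of rotating two necks into each other \cite{Bau}.

Give $Y/\tau$ a product, flat or round metric. Since $H^2_-(Y)=0$, the real structure on $Y$ has an invariant connection with flat determinant. Extend these data over each $W_i$ so that they are products on a collar. For large $\Lambda$, form
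\begin{gather*}
\widehat W_1=W_1\cup\big([-3\Lambda,\infty)\times Y\big),\qquad
\widehat W_2=\big((-\infty,3\Lambda]\times Y\big)\cup W_2,\\
M_\Lambda=W_1\cup\big([-3\Lambda,3\Lambda]\times Y\big)\cup W_2 .
\end{gather*}
Up to a shift of the neck coordinate $t$, the first two do not depend on $\Lambda$.

On these manifolds, and on $\R\times Y$, define $F$ by \eqref{eq:SW} with $d^*a$ replaced by $d_w^*a=w^{-1}d^*(wa)$. In case (A), take $w=1$. In case (B), take $w$ to be a positive invariant function which is a constant multiple of $e^{-t}$ on the neck. On $M_\Lambda$ we can deform $w$ to $1$, so this change does not affect the degree. Write
\[
F=F_0+f,\qquad F_0=L+Q,
\]
where $L=\cD\oplus D_{A_0}$ is linear, $\cD=(d_w^*,d^+)$, the term $Q$ is pointwise quadratic, and $f$ is supported in $W_1\cup W_2$. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the $L^2$ and $L^2_1$ norms. Constants $C$ are independent of $\Lambda$.

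\begin{lemma}\label{lem:linear}
On the neck, $L=\partial_t+B$ for an invertible self-adjoint elliptic operator $B$ on $Y$. On each $\widehat W_i$, the operator $\cD$ is injective.
\end{lemma}

\begin{proof}
Write $a=b+g\,dt$. With the usual identifications of bundles,
\[
B(b,g,\phi)=(*db-dg,\ -d^*b-\kappa g,\ D_Y\phi),
\]
where $\kappa=0$ in case (A) and $\kappa=1$ in case (B). Suppose $(b,g,\phi)$ is in the kernel. Then $db=0$ and $dg=0$. In case (A), $g$ is an anti-invariant constant, so $g=0$. In case (B), integrating $d^*b=-g$ over each component gives $g=0$. Then $b$ is harmonic, so $b=0$.

The operator $D_Y$ is invertible if the scalar curvature is positive. On the flat torus a harmonic spinor is parallel. If a nonzero one existed, the parallel spinors would form a copy of $\mathbb C^2$. Since $\tau$ is a translation, $\iota$ would act on this space antilinearly and commute with Clifford multiplication. Such a map is a multiple of the quaternionic structure $j$, which contradicts $\iota^2=1$.

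Now let $a\in L^2_1(\widehat W_i)$ satisfy $\cD a=0$. It decays exponentially, and Stokes' theorem gives $da=0$. So $a=dh$, where $h$ is anti-invariant, tends to a constant along each end, and satisfies $d^*(w\,dh)=0$. If $w$ is bounded, integration by parts gives $dh=0$. Otherwise we are on $\widehat W_2$ in case (B). There each component has a single end, and $dh=0$ by the maximum principle.
\end{proof}

It follows that $L$ is invertible on $\R\times Y$ and Fredholm on $\widehat W_i$ \cite{APS}. Choose a smooth function $\theta(t)$ with $\theta=0$ for $t\leq-\Lambda$, $\theta=\pi/2$ for $t\geq\Lambda$, and $|\theta'|\leq1/\Lambda$. The formula
\[
U(x_1,x_2)=(\cos\theta\, x_1+\sin\theta\, x_2,\ -\sin\theta\, x_1+\cos\theta\, x_2)
\]
identifies sections over $\widehat W_1\sqcup\widehat W_2$ with sections over $M_\Lambda\sqcup(\R\times Y)$. Both $U$ and $U^{-1}$ are uniformly bounded on $L^2$ and on $L^2_1$. The difference $U^{-1}LU-L$ has order zero, is supported in $|t|\leq\Lambda$, and has norm at most $1/\Lambda$. In particular, the index on $M_\Lambda$ is the sum of the indices on $\widehat W_1$ and $\widehat W_2$.

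\begin{lemma}\label{lem:apriori}
Consider one of $\widehat W_1$, $\widehat W_2$, $M_\Lambda$ or $\R\times Y$. Let $W$ be $W_1$, $W_2$, $W_1\sqcup W_2$ or $\emptyset$, respectively. Then for $x=(a,\phi)$,
\begin{equation}\label{eq:key}
\|x\|_1\leq C(r+r^{3/2}),\qquad\text{where } r=\|F_0(x)\|+\|\phi\|_{L^2(W)}.
\end{equation}
Moreover, $\|x\|_1$ is bounded in terms of $\|F(x)\|$, uniformly in $\Lambda$, and $F$ is a proper Fredholm map.
\end{lemma}

\begin{proof}
On $\widehat W_i$ and $\R\times Y$, Lemma \ref{lem:linear} gives
\[
\|a\|_1\leq C\|\cD a\|,\qquad \|\phi\|_1\leq C\big(\|D_{A_0}\phi\|+\|\phi\|_{L^2(W)}\big).
\]
Conjugating by $U$ gives the same estimates on $M_\Lambda$ for large $\Lambda$.

Put $A=A_0+a$ and $\eta=d^+a-q(\phi)$. Outside $W$ the scalar curvature is non-negative and $A_0^t$ is flat. The Weitzenb\"ock formula therefore gives
\[
\tfrac12\|\phi\|_{L^4}^4\leq\|D_A\phi\|^2+C\|\eta\|\,\|\phi\|_{L^4}^2+C\|\phi\|^2_{L^2(W)} .
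\]
Hence $\|\phi\|^2_{L^4}\leq Cr$. The first linear estimate now gives $\|a\|_1\leq Cr$. The second gives $\|\phi\|_1\leq C(r+\|a\|_{L^4}\|\phi\|_{L^4})$, and \eqref{eq:key} follows. Since $\|\phi\|_{L^2(W)}\leq Cr^{1/2}$, we also have $r\leq\|F(x)\|+\|f\|+Cr^{1/2}$. This bounds $r$, and so $\|x\|_1$, in terms of $\|F(x)\|$.

Multiplication by an $L^4$ section is a compact operator $L^2_1\to L^2$, so $F$ is Fredholm. Suppose that $F(x_n)$ converges. After passing to a subsequence, $x_n=x+z_n$ with $z_n\to0$ weakly. In the identity
\[
F(x_n)-F(x)=F_0(z_n)+2Q(x,z_n),
\]
the last term tends to zero strongly, and $F_0(z_n)$ tends to zero weakly. The left side converges strongly, so $F_0(z_n)\to0$ strongly. Also $z_n\to0$ in $L^2(W)$. By \eqref{eq:key}, $z_n\to0$.
\end{proof}

We can now define $\deg(W_i,\s)$ just as in the closed case, using the map $F$ on $\widehat W_i$. The estimates are uniform in compact families, so it does not depend on how the data on $Y$ were extended.

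\begin{proposition}\label{prop:product}
For a decomposition of type \textup{(A)} or \textup{(B)},
\[
\deg(M,\s)=\deg(W_1,\s)\cdot\deg(W_2,\s).
\]
\end{proposition}

\begin{proof}
If the index on $M$ is nonzero, both sides vanish. So assume it is zero. Let $F$ be the map on $\widehat W_1\sqcup\widehat W_2$. Let $G=U^{-1}F'U$, where $F'$ is the map on $M_\Lambda\sqcup(\R\times Y)$.

On $\R\times Y$ the only zero is $0$, by \eqref{eq:key}, and it is nondegenerate. Thus $|\deg G|=\deg(M,\s)$. On the other hand, $|\deg F|$ is the product in the statement. This is clear if both pieces have index zero. Otherwise one piece has negative index, so $F$ is not surjective and has degree zero. It remains to compare $F$ and $G$.

Let $\cE$ be the union of $\{t\geq-\Lambda\}\subset\widehat W_1$ and $\{t\leq\Lambda\}\subset\widehat W_2$. The difference $\Delta=G-F$ is supported in $\cE$. It is the sum of $U^{-1}LU-L$ and a pointwise quadratic term $Q'$, so
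\[
\|\Delta(x)\|\leq\Lambda^{-1}\|x\|+C\|x\|^2_{L^4(\cE)} .
\]
By Lemma \ref{lem:apriori}, there is a constant $C_0$, independent of $\Lambda$, such that $\|x\|_1<C_0$ whenever $\|F(x)\|\leq1$ or $G(x)=0$. For a small $\varepsilon>0$, independent of $\Lambda$, put
\[
\cU=\{x:\ \|x\|_1<C_0,\ \ \|x\|_{L^4(\cE)}<\varepsilon\}.
\]
We claim that
\begin{equation}\label{eq:small}
\|x\|_{L^2_1(\cE)}\leq C\Lambda^{-1/2}
\end{equation}
if $x$ is a zero of $F$, a zero of $G$, or a zero of $F+s\Delta$ in $\overline{\cU}$ with $s\in[0,1]$.

Suppose $x$ is of the first or third kind, and take $s=0$ for the first. Since $\|x\|_1\leq C_0$, there are unit segments in $[-2\Lambda,-\Lambda]\times Y\subset\widehat W_1$ and in $[\Lambda,2\Lambda]\times Y\subset\widehat W_2$ on which $x$ has $L^2_1$ norm at most $C\Lambda^{-1/2}$. Cut $x$ off along these segments. The result $z$ agrees with $x$ on $\cE$, and we may view it as a pair of configurations on $\R\times Y$. It satisfies
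\[
\|F_0(z)\|\leq C\Lambda^{-1/2}+Cs\varepsilon\|z\|_1 .
\]
As $\|z\|_1$ is uniformly bounded, \eqref{eq:key} gives $\|z\|_1\leq C\|F_0(z)\|$. For small $\varepsilon$, this proves \eqref{eq:small}.

If $G(x)=0$, then $Ux=(y,0)$ for a zero $y$ on $M_\Lambda$. Cutting $y$ off in the same way on both sides of $[-\Lambda,\Lambda]\times Y$ shows that its $L^2_1$ norm there is at most $C\Lambda^{-1/2}$. This again gives \eqref{eq:small}, and the claim is proved.

Take $\Lambda$ large. By \eqref{eq:small}, $\cU$ contains all zeros of $F$ and of $G$. A zero of $F+s\Delta$ in $\overline{\cU}$ has $\|F(x)\|\leq\|\Delta(x)\|\leq1$ and $\|x\|_{L^4(\cE)}<\varepsilon$, so it lies in $\cU$. The homotopy $F+s\Delta$ is Fredholm, and it is proper on $[0,1]\times\overline{\cU}$. Indeed, the argument of Lemma \ref{lem:apriori} gives $F_0(z_n)+sQ'(z_n)\to0$, where $\|Q'(z_n)\|\leq C\varepsilon\|z_n\|_1$. For small $\varepsilon$, \eqref{eq:key} then gives $z_n\to0$. Therefore $|\deg F|=|\deg G|$.
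\end{proof}

In case (B), a real structure on $W_2$ is the same as a spin$^c$ structure on $V$. Let $\widehat V$ denote $V$ with its cylindrical end.

\begin{lemma}\label{lem:typeB}
In case \textup{(B)}, $\deg(W_2,\s)=1$ if $b_2^+(V)=0$ and the Dirac operator on $\widehat V$ has index zero. Otherwise $\deg(W_2,\s)=0$.
\end{lemma}

\begin{proof}
Here $F$ is the ordinary Seiberg--Witten map on $\widehat V$. An element $(g,\omega)$ of the cokernel of $\cD$ satisfies $w\,d(g/w)+d^*\omega=0$. Applying $d^*$ gives $d^*(w\,d(g/w))=0$. Since $g/w\to0$ along the end, $g=0$ by the maximum principle. So the cokernel is the space of $L^2$ self-dual harmonic forms, which has dimension $b_2^+(V)$ \cite{APS}.

We may assume that $F$ has index zero. It is equivariant for the action of $U(1)$ on spinors, and this action is free where $\phi\neq0$. An isolated compact invariant set of zeros with $\phi\neq0$ contributes nothing to the degree. This is because near such a set, $F$ descends to a Fredholm section of index $-1$, which can be perturbed to have no zeros.

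If $b_2^+(V)>0$, we can subtract a self-dual form from $F$ so that no zero has $\phi=0$. The degree is then $0$. If $b_2^+(V)=0$, exactly one zero has $\phi=0$. We make it nondegenerate by adding a small finite rank complex linear operator to the Dirac operator. The degree is then $1$.
\end{proof}

\subsection{Connected sums, rational blow-downs and circle sums}

\begin{proposition}\label{prop:formulas}
Let $X$ be a closed, oriented, smooth $4$--manifold with $\pi_1\cong\Z_2$.
\begin{enumerate}[\upshape(a)]
\item Suppose $X=X_1\#X_2$ with $X_2$ simply--connected. If $X_2$ is negative definite and $c_1(\s_2)^2=-b_2(X_2)$, then $\deg(X,\s_1\#\s_2)=\deg(X_1,\s_1)$. In all other cases $\deg(X,\s_1\#\s_2)=0$.

\item Let $X'$ be the rational blow-down of a $(-4)$--sphere $C\subset X$, and suppose $\pi_1(X')\cong\Z_2$. There is a degree--preserving bijection between $\cS(X')$ and the set of $\s\in\cS(X)$ with $c(\s)\cdot C=\pm2$. Corresponding structures agree away from $\nu C$.

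\item If $X$ is a circle sum of $X_1$ and $X_2$, then $H^2(X;\Z_\ell)$ is the orthogonal sum of the groups $H^2(X_i;\Z_\ell)$. Moreover, $\cS(X)=\cS(X_1)\times\cS(X_2)$, and
\[
\deg(X,(\s_1,\s_2))=\deg(X_1,\s_1)\deg(X_2,\s_2).
\]

\item Let $\gamma\subset X$ be a circle with $\ell(\gamma)=1$, and let $X'$ be obtained by replacing $\nu\gamma$ with the exterior of $K^{\roll}$. Then $\pi_1(X')\cong\Z_2$, and $X'$ has the same intersection form as $X$. There is a bijection $\cS(X)\to\cS(X')$ which preserves $c$ and multiplies every degree by $3$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{APS}, the Dirac index in Lemma \ref{lem:typeB} is $(c_1^2-\sigma(V))/8$ plus a term that depends only on the boundary. This term vanishes for the round $S^3$. Applying Proposition \ref{prop:product} to $X_1\#X_2$ and to $X_1\#S^4$ proves (a).

The rational ball in (b) has two spin$^c$ structures. Their boundary values are those of the two structures on $\nu C$ with $c_1\cdot C=\pm2$ \cite{FS97}. All four of these have $b_2^+=0$ and $c_1^2-\sigma=0$. So (b) follows from \eqref{eq:fiberproduct}, Proposition \ref{prop:product} and Lemma \ref{lem:typeB}.

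For (c), note that $H^2(\,\cdot\,;\Z_\ell)$ vanishes on $S^1\times S^2$ and on $S^1\times D^3$, and each of these has a unique real structure. Mayer--Vietoris and \eqref{eq:fiberproduct} give the first two assertions. Cutting $S^1\times S^3$ in half shows that $\deg(S^1\times D^3)=1$. Hence $\deg(X_i\setminus\nu\gamma_i,\s_i)=\deg(X_i,\s_i)$, and Proposition \ref{prop:product} gives the formula.

For (d), the exterior of $K^{\roll}$ is a homology $S^1\times D^3$. Its fundamental group modulo the square of a meridian is $\Z_2$, because the branched double cover is simply--connected. This gives the topological statements. By \eqref{eq:fiberproduct}, the exterior has a unique real structure. Applying Proposition \ref{prop:product} to the unknotted $2$--sphere shows that the branched cover of $S^2\times D^2$ has degree one. So the exterior of $K^{\roll}$ has degree $3$ by Theorem \ref{thm:miy}, whereas $\nu\gamma$ has degree one.
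\end{proof}

Part (a) gives a criterion for irreducibility.

\begin{corollary}\label{cor:criterion}
Suppose $\pi_1(X)\cong\Z_2$, that $X$ has a basic structure, and that $X$ is not irreducible. Then there is a class $E\in H^2(X;\R_\ell)$ with $E^2=-1$ and the following property: for every basic $\s$ there is a basic $\s'$ of the same degree with $c(\s')-c(\s)=\pm2E$.
\end{corollary}

\begin{proof}
Since $\Z_2$ is not a nontrivial free product, $X=X_1\#X_2$ with $X_2$ simply--connected and $b=b_2(X_2)>0$. By Proposition \ref{prop:formulas}(a), $X_2$ is negative definite. By Donaldson's theorem \cite{Don}, $H^2(X_2;\Z)$ has an orthogonal basis $E_1,\dots,E_b$ of classes of square $-1$. The characteristic classes of square $-b$ are the sums $\sum\pm E_i$. Take $E=E_1$, and obtain $\s'$ from $\s$ by changing the sign of $E_1$.
\end{proof}

\subsection{The effect of knot surgery}

\begin{lemma}\label{lem:ZK}
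For $J\in\{O,K\}$, the manifold $Z_J$ has exactly two real structures $\ft_0$ and $\ft_1$. Their restrictions to $T^3$ are distinct and do not depend on $J$. For a flat metric on $T^3$,
\[
\deg(Z_O,\ft_0)=\deg(Z_O,\ft_1)=\deg(Z_K,\ft_1)=1,\qquad \deg(Z_K,\ft_0)=3 .
\]
\end{lemma}

\begin{proof}
Since $J$ has determinant one, the homology of $S^3\setminus\nu J$ with coefficients in $\Z_\ell$ consists of $\Z_2$ in degree zero. Hence $H^2(Z_J;\Z_\ell)\cong\Z_2$, and there are at most two real structures.

Let $\Sigma$ be the double cover of $S^3$ branched along $J$. It is a homology sphere. The covering involution has a lift $\hat\tau$ of order four to the spin bundle, and $\iota=j\hat\tau$ is a real structure. Let $\ft_0$ be its pullback to $S^1\times\Sigma$. Let $\ft_1$ be the twist of $\ft_0$ by the flat line bundle with holonomy $-1$ around $S^1$. We use the same names for their restrictions to $\widetilde Z_J\subset S^1\times\Sigma$.

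On the boundary of the knot exterior in $\Sigma$, the spin structure is the one which bounds along both the meridian and the longitude. It determines $\iota$ up to sign, and $\pm\iota$ are isomorphic. So the boundary values of $\ft_0$ and $\ft_1$ do not depend on $J$. They are distinct, because their invariant flat connections are unique up to gauge and have different holonomy along $\zeta$.

Next we show that $\deg(S^1\times\Sigma,\ft_1)=1$. Use a product metric and a flat $A_0^t$. Pull a zero of $F$ back to $\R\times\Sigma$ and put it in temporal gauge. It is a gradient trajectory of the Chern--Simons--Dirac functional and is periodic up to gauge, so it is constant. The gauge transformation that closes it up has the form $-e^{ih}$ with $h\circ\tau=-h$. It fixes the connection, so $h$ is constant, and hence $h=0$. It also fixes the spinor, which must therefore vanish. Thus the only zero of $F$ is the origin. This zero is nondegenerate, since $\beta^1=\beta^+=0$ and $D^*D=-\partial_t^2+D_\Sigma^2$ is positive on antiperiodic spinors.

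Cutting $S^1\times\Sigma$ along $\partial\widetilde Z_J$ and applying Proposition \ref{prop:product} gives $\deg(Z_J,\ft_1)=1$. Likewise $\deg(Z_O,\ft_0)=1$, because $\deg(S^1\times S^3,\ft_0)=1$.

Finally, the roll spun knot of $J$ is constructed as a union
\[
(S^4,J^{\roll})=(H,S_0)\cup Z_J .
\]
Here $H$ is a neighborhood of a pair of twin spheres, $S_0$ is one of the two spheres, and the gluing map does not depend on $J$ \cite{Lit,Miy}. The branched double cover restricts on $Z_J$ to the cover defined by $\ell$, and $O^{\roll}$ is unknotted. For $J=O$, the real structure on the branched cover $S^4$ restricts to some $\mathfrak h$ on $\widetilde H$ and to some $\ft_i$ on $\widetilde Z_O$. Proposition \ref{prop:product} gives $\deg(\widetilde H,\mathfrak h)=1$. For $J=K$, the structures $\mathfrak h$ and $\ft_i$ glue to the real structure of Theorem \ref{thm:miy}. Hence $\deg(Z_K,\ft_i)=3$, and this forces $i=0$.
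\end{proof}

\begin{proposition}\label{prop:knot}
Let $X$, $T$ and $X_K$ be as in Lemma \ref{lem:knottop}. There is a bijection $\cS(X)\cong\cS(X_K)$ under which corresponding structures agree on $X\setminus\nu T$. It preserves $c$ under an isometry $H^2(X;\R_\ell)\cong H^2(X_K;\R_\ell)$, and
\[
\deg(X_K,\s)=\begin{cases}3\deg(X,\s)&\text{if }\s|_{\nu T}=\ft_0,\\ \deg(X,\s)&\text{if }\s|_{\nu T}=\ft_1.\end{cases}
\]
For $u\in H^2(X;\Z_\ell)$, the structures $\s$ and $\s+u$ fall into different cases if and only if $\langle u,[T]\rangle=1\bmod2$.
\end{proposition}

\begin{proof}
The bijection and the formula follow from \eqref{eq:fiberproduct}, Proposition \ref{prop:product} and Lemma \ref{lem:ZK}. Cohomology with coefficients in $\R_\ell$ vanishes on $T^3$ and on $Z_J$. So $H^2(X;\R_\ell)$ and $H^2(X_K;\R_\ell)$ are both identified with $H^2(X\setminus\nu T;\R_\ell)$ by restriction. The last assertion holds because reduction mod $2$ is an isomorphism $H^2(T;\Z_\ell)\to H^2(T;\Z_2)$.
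\end{proof}

\subsection{Square zero tori from projective planes}
Call an embedded $\mathbb{RP}^2$ \emph{good} if it has normal Euler number $-2$ and $\ell$ is nonzero on it. The next lemma supplies the tori for our knot surgeries.

\begin{lemma}\label{lem:torus}
For $i=1,2$, let $\pi_1(X_i)\cong\Z_2$ and let $P_i\subset X_i$ be a good projective plane. There is a circle sum $X$ of $X_1$ and $X_2$, along circles in $\nu P_1$ and $\nu P_2$, which contains a square zero torus $T$ with $\ell|_T\neq0$. The torus lies in the part of $X$ coming from $\nu P_1\cup\nu P_2$, and for $u_i\in H^2(X_i;\Z_\ell)$,
\[
\langle u_1+u_2,[T]\rangle=\langle u_1,[P_1]\rangle+\langle u_2,[P_2]\rangle \bmod 2 .
\]
Given a sphere that meets $P_i$ transversely in one point, we can arrange that it survives in $X$ and meets $T$ transversely in one point.
\end{lemma}

\begin{proof}
Inside a small ball, form the connected sum of $P_i$ with an unknotted projective plane of normal Euler number $+2$. The result is a Klein bottle $\mathcal B_i$ which is homologous to $P_i$ mod $2$. Its normal Euler number is zero, so it has a nowhere vanishing normal vector field $v_i$. Let $\gamma_i\subset\mathcal B_i$ be a two--sided non-separating curve. It passes once through each of the two crosscaps, so $\ell(\gamma_i)=1$. We choose the ball and the curve away from the given sphere.

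Since $\gamma_i$ is two--sided and $X_i$ is oriented, there is an oriented framing $\nu\gamma_i\cong S^1\times D^3$ in which
\[
\mathcal B_i\cap\nu\gamma_i=S^1\times[-1,1]e_1\qquad\text{and}\qquad v_i=e_2 .
\]
Form the circle sum using the reflection in the third coordinate. The two annuli $A_i=\mathcal B_i\setminus\nu\gamma_i$ then glue to a closed surface $T$.

Because $\mathcal B_i$ is non-orientable, an orientation of $A_i$ induces the same direction of $S^1$ on its two boundary circles. So $A_1$ and $A_2$ can be oriented compatibly, and $T$ is a torus. The fields $v_1$ and $v_2$ glue to a nowhere vanishing normal field, so $T^2=0$. The torus contains a parallel copy of $\gamma_1$, so $\ell|_T\neq0$.

The class $u_i$ is Poincar\'e dual to a surface in $X_i\setminus\nu\gamma_i$, and the same surface represents it in $X$. This surface meets $T$ exactly where it meets $\mathcal B_i$, which gives the formula.
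\end{proof}

\section{Building blocks from a real quartic}\label{sec:blocks}

\subsection{The quartic}
In $\mathbb{CP}^3$, consider the four planes
\[
\Pi_0=\{x_3=0\},\qquad \Pi_\pm=\{x_2=\pm ix_3\},\qquad \Pi_1=\{x_0=0\}.
\]
The first three contain the line $l=\{x_2=x_3=0\}$. Choose generic positive definite real quadratic forms $q_1$ and $q_2$. Then each quadric $\{q_i=0\}$ is transverse to the four planes and to $l$. Also, the curve $\{q_1=q_2=0\}$ misses the four lines along which two of the planes meet. Set
\[
\widetilde N=\{\,q_1q_2+\epsilon\,x_0x_3(x_2^2+x_3^2)=0\,\}.
\]
At a base point of this pencil, the differentials of the two quartics are either independent, or exactly one of them vanishes. So for $\epsilon\neq0$ the surface is smooth at the base points. By Bertini's theorem, $\widetilde N$ is a smooth K3 surface for general $\epsilon$. We take $\epsilon$ small and real, so that $\widetilde N$ has no real points.

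Complex conjugation is then a free involution $\tau$. The quotient $N=\widetilde N/\tau$ has $\pi_1\cong\Z_2$, $e=12$ and $\sigma=-8$. Thus $b_2^+(N)=1$ and $\beta^+(\widetilde N)=2$. The following computation is known; compare \cite{Nak,Bar}.

\begin{lemma}\label{lem:K3}
$N$ has exactly one basic structure. It has $c=0$ and degree $2$.
\end{lemma}

\begin{proof}
Use the Ricci-flat K\"ahler metric in the hyperplane class, which is $\tau$--invariant by uniqueness. The index of $F$ is zero exactly when $c(\s)^2=0$. At a zero of $F$, the Weitzenb\"ock formula gives $\phi=0$, so $c(\s)$ is anti-self-dual. Hence a basic structure has $c(\s)=0$. There is at most one such structure, because $H_1(N;\Z_\ell)=0$ and so $H^2(N;\Z_\ell)$ is torsion free. Conjugation on $\Lambda^{0,*}$ provides one.

For this structure, take $A_0$ to be the Levi-Civita connection. The only zero of $F$ is the origin. The kernel of $L$ is the plane of invariant parallel spinors. Its cokernel is the plane of invariant parallel imaginary self-dual forms. The map $F$ sends the kernel into the cokernel by $-q$, so this is its Lyapunov--Schmidt reduction. In an invariant parallel frame, $q$ sends $\phi\in\R^2$ to the traceless symmetric matrix $\phi\phi^T-\frac12|\phi|^2$. This map has degree $\pm2$.
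\end{proof}

The surface $\widetilde N$ contains the smooth conics
\[
C_0=\{q_1=0\}\cap\Pi_0,\qquad C_\pm=\{q_1=0\}\cap\Pi_\pm,\qquad C_1=\{q_2=0\}\cap\Pi_1 ,
\]
each of square $-2$. The conics $C_0$ and $C_1$ are disjoint and $\tau$--invariant, while $\tau$ exchanges $C_+$ and $C_-$. Any two of $C_0,C_+,C_-$ meet transversely, and they do so exactly at the two points $z,\bar z$ of $\{q_1=0\}\cap l$.

\subsection{The blocks}

\begin{proposition}\label{prop:blocks}
There are closed $4$--manifolds $N_0,N_1,N_2$ and $N'$ with $\pi_1\cong\Z_2$, with the following properties. The manifold $N_p$ has $(e,\sigma)=(12+p,-8-p)$ and contains $p$ disjoint good projective planes. The manifold $N'$ has $(e,\sigma)=(12,-8)$ and contains one good projective plane. In each of the four manifolds there are a real structure $\s_\emptyset$ and classes $u_i\in H^2(\,\cdot\,;\Z_\ell)$, one for each plane $P_i$, such that:
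\begin{enumerate}[\upshape(i)]
\item The basic structures are $\s_\emptyset+\sum_{i\in I}u_i$, where $I$ ranges over all sets of indices. Each has degree $2$.
\item The $u_i$ are pairwise orthogonal and linearly independent over $\R$, and $\langle u_i,[P_j]\rangle=\delta_{ij}\bmod2$.
\item In $N_p$, the class $u_i$ is dual to an embedded $(-1)$--sphere which meets $P_i$ transversely in one point and misses any other $P_j$. In $N'$, we have $u_1^2=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N_0=N$. Let $N_1=N\#\CPb$ be the quotient of the blow-up of $\widetilde N$ at $z$ and $\bar z$. For $N_2=N\#2\CPb$, blow up in addition a conjugate pair of points on $C_1$. A conic that has been blown up twice becomes an invariant $(-4)$--sphere. Its quotient is a good projective plane which meets the corresponding exceptional sphere once. Properties (i)--(iii) for $N_p$ follow from Lemma \ref{lem:K3} and Proposition \ref{prop:formulas}(a).

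In $\widetilde N_1$, the proper transforms $C_0',C_+',C_-'$ are pairwise disjoint $(-4)$--spheres. So $C_\pm'$ descend to an embedded $(-4)$--sphere $C\subset N_1$ which is disjoint from the good plane $P_1=C_0'/\tau$. Let $N'$ be the rational blow-down of $C$. It has $(e,\sigma)=(12,-8)$ and contains $P_1$.

To see that $\pi_1(N')\cong\Z_2$, consider the elliptic fibration
\[
\frac{q_1}{x_0x_3}=-\epsilon\,\frac{x_2^2+x_3^2}{q_2}\colon\ \widetilde N\to\mathbb{CP}^1 .
\]
Its fiber over $0$ is $\Phi=C_+\cup C_-$. An elliptic K3 surface has no multiple fibers, and its fiber class is primitive. So $\pi_1(\widetilde N\setminus\Phi)$ is generated by the image of a regular fiber, and it is therefore abelian. It equals the cokernel of the map $H_2(\widetilde N)\to\Z^2$ given by intersection with $C_\pm$. By unimodularity, this cokernel vanishes if $\Phi$ and $C_+$ span a primitive sublattice.

Suppose that $a\Phi+bC_+=dy$ for an integral class $y$ and an integer $d>0$. Then $y^2=-2b^2/d^2$ is an even integer, so $d$ divides $b$. Since $\Phi$ is primitive, $d$ also divides $a$. Thus $\widetilde N\setminus\Phi$ is simply--connected. The same then holds for $\widetilde N_1\setminus(C_+'\cup C_-')$, which contains it as the complement of two curves. The fundamental group of the rational ball is generated by its boundary, so the double cover of $N'$ is simply--connected.

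Let $E_z$ and $E_{\bar z}$ be the exceptional curves. The two basic structures of $N_1$ have $c=\pm(E_z+E_{\bar z})$, and these classes evaluate to $\pm2$ on $C_+'$. By Proposition \ref{prop:formulas}(b), $N'$ has exactly two basic structures, both of degree $2$. Call them $\s_\emptyset$ and $\s_\emptyset+u_1$. They agree with the basic structures of $N_1$ near $P_1$, so $\langle u_1,[P_1]\rangle=1\bmod2$. Over $\R$, the class $u_1$ is, up to sign, the projection of $E_z+E_{\bar z}$ to the orthogonal complement of $C'_\pm$:
\[
\pm u_1=E_z+E_{\bar z}+\tfrac12(C_+'+C_-').
\]
This class has square zero. It is nonzero, since it pairs nontrivially with $C_0'$.
\end{proof}

\section{Irreducible copies of $R_{m,n}$ when $c_1^2<0$}\label{sec:proof}

We now prove Theorem \ref{thm:main}. Write
\[
m=2r-1,\qquad n=5m+4+k,\qquad j=\lceil k/2\rceil .
\]
The hypothesis says that $1\leq k\leq 2r-2$, so $1\leq j\leq r-1$.

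\subsection{The construction}
Choose $r$ blocks from Proposition \ref{prop:blocks} as follows:
\[
X_1=\begin{cases}N_1&\text{if $k$ is even,}\\ N'&\text{if $k$ is odd,}\end{cases}\qquad
X_i=\begin{cases}N_2&\text{if }2\leq i\leq j,\\ N_1&\text{if }i=j+1,\\ N_0&\text{if }j+2\leq i\leq r.\end{cases}
\]
Together they contain $2j$ good projective planes. Number these $P_1,\dots,P_{2j}$ so that $P_{2i-1}\subset X_i$ and $P_{2i}\subset X_{i+1}$, and number the classes $u_1,\dots,u_{2j}$ accordingly.

For $1\leq i\leq j$, join $X_i$ to $X_{i+1}$ by applying Lemma \ref{lem:torus} to $P_{2i-1}$ and $P_{2i}$. Attach the remaining blocks by circle sums away from all of the surfaces involved. Call the result $X^0$. It has $\pi_1\cong\Z_2$ and contains disjoint square zero tori $T_1,\dots,T_j$, on each of which $\ell$ is nonzero. The $(-1)$--sphere dual to $u_{2i}$ meets $T_i$ transversely in one point and misses the other tori.

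Let $X$ be the result of knot surgery on each of $T_1,\dots,T_j$. Applying Lemma \ref{lem:knottop} to one torus at a time shows that $\pi_1(X)\cong\Z_2$ and that $X$ has the intersection form of $X^0$. This form is odd, since $X^0$ contains a $(-1)$--sphere. Adding up the invariants of the blocks gives
\[
e(X)=12r+k,\qquad \sigma(X)=-8r-k .
\]
Hence $b_2^+(X)=2r-1=m$ and $b_2^-(X)=10r-1+k=n$. By Proposition \ref{prop:top}, $X$ is homeomorphic to $R_{m,n}$.

\subsection{The basic structures}
By Propositions \ref{prop:formulas}(c) and \ref{prop:blocks}, the basic structures of $X^0$ are
\[
\s_I=\s_\emptyset+\sum_{h\in I}u_h,\qquad I\subset\{1,\dots,2j\},
\]
and each has degree $2^r$. The classes $u_h$ are pairwise orthogonal and linearly independent. They have square $-1$, except that $u_1^2=0$ when $k$ is odd. By Lemma \ref{lem:torus}, $\langle u_h,[T_i]\rangle=1\bmod2$ exactly when $h\in\{2i-1,2i\}$.

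By Proposition \ref{prop:knot}, the basic structures of $X$ are indexed by the same sets $I$ and have the same classes $c(\s_I)$. Moreover, there are fixed $\delta_1,\dots,\delta_j\in\Z_2$ such that
\begin{equation}\label{eq:degrees}
\deg(X,\s_I)=2^r\,3^{\,\omega(I)},\qquad
\omega(I)=\#\big\{\,i:\ |I\cap\{2i-1,2i\}|\equiv\delta_i \bmod 2\,\big\}.
\end{equation}
In particular, adding one element to $I$ always changes the degree.

\subsection{Irreducibility}
Suppose that $X$ is not irreducible, and let $E$ be the class given by Corollary \ref{cor:criterion}. Applying the corollary to $\s_\emptyset$ gives a set $I$ with
\[
\pm E=\sum_{h\in I}u_h,\qquad \deg(X,\s_I)=\deg(X,\s_\emptyset).
\]
Since $E^2=-1$, the set $I$ contains exactly one index $h$ with $u_h^2=-1$. By \eqref{eq:degrees}, $I\neq\{h\}$. So $k$ is odd, $I=\{1,h\}$, and $\pm E=u_1+u_h$.

Now apply the corollary to $\s_{\{1\}}$. It gives a set $I'$ with
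\[
\sum_{h'\in I'}u_{h'}=u_1\pm(u_1+u_h).
\]
The right side is $2u_1+u_h$ or $-u_h$. Either possibility contradicts linear independence. Therefore $X$ is irreducible.

\subsection{Infinitely many smooth structures}
Let $X(p)$ be obtained from $X$ by applying Proposition \ref{prop:formulas}(d) a total of $p$ times. By Proposition \ref{prop:top}, it is homeomorphic to $R_{m,n}$. Its degrees are those in \eqref{eq:degrees} multiplied by $3^p$, so the argument above shows that it is irreducible.

The largest degree of a real structure on $X(p)$ is $2^r3^{j+p}$. A diffeomorphism $X(p)\to X(p')$ preserves orientation because $\sigma\neq0$, and it lifts to an equivariant diffeomorphism of universal covers. It therefore forces $p=p'$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Summary of progress}\label{sec:summary}

For $m<n\leq5m+4$, Corollary \ref{cor:region} is contained in \cite[Theorem 1]{AM}. Theorem \ref{thm:main} gives the remaining values of $n$, and reversing orientation gives $R_{n,m}$. For each odd $m$ we add $m-1$ points above the line $c_1^2=0$:
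\[
\begin{array}{c|c|c|c}
m&\text{largest $n$ in \cite{AM}}&\text{new values of $n$}&\text{new values of $c_1^2$}\\ \hline
3&19&20,\,21&-1,\,-2\\
5&29&30,\dots,33&-1,\dots,-4\\
7&39&40,\dots,45&-1,\dots,-6\\
9&49&50,\dots,57&-1,\dots,-8
\end{array}
\]

\begin{rmk}
The range $n>6m+3$ remains open. Each circle sum in our construction raises $b_2^+$ by two and accounts for two blow-ups, and this is where the slope $6$ comes from. We have no reason to believe that it is optimal. In particular, we obtain nothing new for $m=1$.
\end{rmk}

\begin{rmk}
The case of even $m$ with $c_1^2<0$, which includes the definite manifolds $R_{0,n}$ with $n\geq5$, also remains open. The degree cannot reach it. When $F$ has index zero, its Dirac part has real index $\beta^+=m+1$. If this number is odd, the symmetry $\phi\mapsto-\phi$ reverses the sign of the degree, so every degree vanishes.
\end{rmk}

\begin{rmk}
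Our argument depends on the covering involution, and it does not settle the $3/2$--conjecture for simply--connected manifolds. Blowing down the exceptional spheres in $X^0$ turns $T_i$ into a torus of positive square. The adjunction inequality forbids such a torus in a manifold with $b_2^+>1$ and nonzero ordinary Seiberg--Witten invariants. The real degree tolerates it because $\tau$ preserves the orientation of its lift, so the torus contributes nothing to $\beta^+$.
\end{rmk}

\begin{thebibliography}{ABBKP}

\bibitem[ABBKP]{ABBKP} A.~Akhmedov, S.~Baldridge, R.~\.I.~Baykur, P.~Kirk and B.~D.~Park, \emph{Simply connected minimal symplectic $4$--manifolds with signature less than $-1$}, J. Eur. Math. Soc. 12 (2010).

\bibitem[AM]{AM} M.~Arabadji and P.~Morgan, \emph{Geography of irreducible $4$--manifolds with order two fundamental group}, arXiv:2502.07689.

\bibitem[APS]{APS} M.~F.~Atiyah, V.~K.~Patodi and I.~M.~Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

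\bibitem[Bar]{Bar} D.~Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

\bibitem[Bau]{Bau} S.~Bauer, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: II}, Invent. Math. 155 (2004).

\bibitem[Bay]{Bay} R.~\.I.~Baykur, \emph{Small exotic $4$--manifolds with signature zero}, arXiv:2611.39081.

\bibitem[BSS1]{BSS1} R.~\.I.~Baykur, A.~I.~Stipsicz and Z.~Szab\'o, \emph{Smooth structures on four-manifolds with finite cyclic fundamental groups}, arXiv:2406.09007.

\bibitem[BSS2]{BSS2} R.~\.I.~Baykur, A.~I.~Stipsicz and Z.~Szab\'o, \emph{Irreducible exotic $\CP\#7\CPb$'s with free involutions}, arXiv:2609.26450.

\bibitem[Don]{Don} S.~K.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem[ET]{ET} K.~D.~Elworthy and A.~J.~Tromba, \emph{Degree theory on Banach manifolds}, Proc. Sympos. Pure Math. 18, Part 1, Amer. Math. Soc., 1970.

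\bibitem[FS80]{FS80} R.~Fintushel and R.~J.~Stern, \emph{Constructing lens spaces by surgery on knots}, Math. Z. 175 (1980).

\bibitem[FS97]{FS97} R.~Fintushel and R.~J.~Stern, \emph{Rational blowdowns of smooth $4$--manifolds}, J. Differential Geom. 46 (1997).

\bibitem[FS98]{FS98} R.~Fintushel and R.~J.~Stern, \emph{Knots, links, and $4$--manifolds}, Invent. Math. 134 (1998).

\bibitem[HK93]{HK} I.~Hambleton and M.~Kreck, \emph{Cancellation, elliptic surfaces and the topology of certain four-manifolds}, J. Reine Angew. Math. 444 (1993).

\bibitem[HK06]{HaK} M.~J.~D.~Hamilton and D.~Kotschick, \emph{Minimality and irreducibility of symplectic four-manifolds}, Int. Math. Res. Not. (2006).

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[LLP]{LLP} A.~S.~Levine, T.~Lidman and L.~Piccirillo, \emph{New constructions and invariants of closed exotic $4$--manifolds}, arXiv:2307.08130.

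\bibitem[Li]{Li} J.~Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10768.

\bibitem[Lit]{Lit} R.~A.~Litherland, \emph{Deforming twist-spun knots}, Trans. Amer. Math. Soc. 250 (1979).

\bibitem[Miy]{Miy} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in $4$--manifolds and exotic $P^2$--knots}, arXiv:2312.02041.

\bibitem[MPT]{MPT} J.~Miyazawa, J.~Park and M.~Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv:2504.03270.

\bibitem[Nak]{Nak} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$--monopole invariants}, J. Differential Geom. 101 (2015).

\bibitem[SS]{SS} A.~I.~Stipsicz and Z.~Szab\'o, \emph{Definite four-manifolds with exotic smooth structures}, arXiv:2310.16156.

\bibitem[Tau]{Tau} C.~H.~Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

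\bibitem[TW]{TW} G.~Tian and S.~Wang, \emph{Orientability and real Seiberg--Witten invariants}, Internat. J. Math. 20 (2009).

\bibitem[Tor]{Tor} R.~Torres, \emph{Geography and botany of irreducible non-spin symplectic $4$--manifolds with abelian fundamental group}, Glasg. Math. J. 56 (2014).

\end{thebibliography}

\end{document}
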